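\documentclass[11pt,twoside]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\sprod}[2]{\langle #1,#2\rangle}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Rea}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{On the Uniqueness and Non-Degeneracy of the Magnetic Pekar Minimizer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
First, we prove that in a constant magnetic field of arbitrary strength the minimizer of the Pekar functional is unique up to a phase and a magnetic translation, and we classify all positive solutions of the associated Choquard equation. Second, we prove that the minimizer is non-degenerate, and that the minimal energy is a real analytic, strictly convex function of the field strength.
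\end{abstract}

\section{Introduction}
In Pekar's approximation, the energy of a polaron in a constant magnetic field of strength $B>0$ is
\begin{equation}\label{pekar}
\EE^B(\ph)=\int|D_A\ph|^2\,dx-\int\frac{|\ph(x)|^2|\ph(y)|^2}{|x-y|}\,dxdy,
\end{equation}
where $D_A=-i\nabla+A$, $A(x)=\frac B2(-x_2,x_1,0)$, and $\ph\in H^1_A(\R^3)$ is normalized in $L^2$. Every linear vector potential with non-zero curl takes this form after a rotation and a change of gauge. Critical points solve the magnetic Choquard equation
\begin{equation}\label{choquard}
D_A^2\ph-2\big(|\ph|^2*|x|^{-1}\big)\ph=\lambda\ph ,
\end{equation}
and both \eqref{pekar} and \eqref{choquard} are invariant under the phase shifts and magnetic translations
\begin{equation}\label{group}
\ph(x)\mapsto e^{i\gamma}e^{-iA(v)\cdot x}\ph(x-v),\qquad \gamma\in\R,\ v\in\R^3.
\end{equation}
Griesemer, Hantsch and Wellig \cite{GHW} proved that \eqref{pekar} has a minimizer. We show that, for \emph{every} $B>0$, the minimizer is unique up to \eqref{group} (Theorem~\ref{unique}) and that the Hessian has no zero modes other than those generated by \eqref{group} (Theorem~\ref{nondeg}). The uniqueness is not confined to minimizers: for each $\lambda<B$, equation \eqref{choquard} has exactly one positive solution in $H^1_A(\R^3)$, up to translations along the field.

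For $B=0$, the minimizer is unique by the work of Lieb \cite{Lieb77}, it is non-degenerate \cite{Lenzmann,WW}, and Ma and Zhao \cite{MZ} showed that there are no other positive solutions. These proofs reduce the problem to an ordinary differential equation by spherical symmetry, which a magnetic field destroys. The uniqueness results for $B>0$ that we know of are all perturbative. Guo, Wu and Yao \cite{GWY} prove uniqueness and non-degeneracy of least action solutions in weak fields, following the treatment of local nonlinearities in \cite{BNV}; see \cite{LLL} for a large mass result with an electric potential. Closest to the present paper is the work of Wu and Zhang \cite{WZ}. They prove, for all $B$, that minimizers are axially symmetric and that the problem reduces to a Pekar functional with a transverse harmonic potential. For the latter they obtain uniqueness of the minimizer when the confinement is sufficiently weak or sufficiently strong, the second case building on the strong field analysis of Frank and Geisinger \cite{FG}. Intermediate fields seem to have remained open, as has the classification of positive solutions.

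Our proof replaces the ordinary differential equation by an order relation: we compare densities through their \emph{Fourier transforms}. The Coulomb kernel respects this order, and so does the map from a potential to its ground state density. The second fact is a correlation inequality of Ginibre type \cite{Ginibre,MMP}. Inequalities of this kind for Schr\"odinger operators are due to Miyao \cite{Miyao}, and we prove the version we need with Lieb's reflection positivity argument \cite{Lieb89}. Dilations produce strict supersolutions for this order, so that the sliding method \cite{BN} can be run in momentum space. This requires the density to have a positive Fourier transform. We obtain that property by showing that every positive solution is a superposition of centered Gaussians. Gaussian representations of radial solutions have recently been used, for a different system, by Chen and Wang \cite{CW}.

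In the second part of the paper the same order relation, linearized, excludes zero modes of the Hessian that share the symmetries of the minimizer. The other zero modes are determined by ground state substitutions. It follows that the energy grows quadratically with the distance from the set of minimizers, and that the minimal energy is real analytic and strictly convex on $0<B<\infty$. For local nonlinearities, convexity near $B=0$ was found in \cite{BNV}. We do not treat external electric potentials.

Uniqueness is proved in Section~2, non-degeneracy in Section~3, and Section~4 concerns the dependence on the parameters. The appendix contains the symmetry results that we use, including a proof of the reduction of Wu and Zhang by the level set method of Erd\H os \cite{Erdos}. We claim no novelty for these.

\section{Uniqueness of the Minimizer}
We write $x=(x_\perp,z)$, we let $(r,\theta)$ be polar coordinates for $x_\perp$, and we set $a:=|A|=Br/2$. Then
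$$
D_A^2=H_B-iB\partial_\theta,\qquad H_B:=-\Delta+a^2,
$$
and both $D_A^2$ and $H_B$ are bounded below by $B$. The form domain of $H_B$ is $X=\{u\in H^1(\R^3)\mid ru\in L^2\}$. A function is called \emph{symmetric} if it depends on $r$ and $|z|$ only, and \emph{even} if it is invariant under $x\mapsto-x$. The $L^2$-norm is denoted by $\|\cdot\|$, and $\hat f(k)=\int e^{-ik\cdot x}f(x)\,dx$. For real $\rho,\rho'$ we set
$$
V_\rho:=\rho*|x|^{-1},\qquad D(\rho,\rho'):=\int V_\rho\,\rho'\,dx=\frac1{2\pi^2}\int\hat\rho\,\overline{\hat\rho'}\,\frac{dk}{|k|^2},\qquad D(\rho):=D(\rho,\rho).
$$
Let $C(B)$ be the infimum of \eqref{pekar} over normalized $\ph$. We use from \cite[Theorem~2.3 and Lemma~2.1]{GHW} that it is attained, and that every minimizing sequence has a subsequence which, after transformations \eqref{group}, converges in $H^1_A(\R^3)$ to a minimizer.

Let $W$ be real, continuous, and vanishing at infinity. Then the essential spectrum of $H_B-W$ is $[B,\infty)$. If $\inf\sigma(H_B-W)<B$, this infimum is a simple isolated eigenvalue with a positive normalized eigenfunction, the \emph{ground state}, and every non-negative eigenfunction is a multiple of it. This is the case whenever $W>0$, as the trial functions $e^{-Br^2/4}e^{-\eps|z|}$ show.

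A \emph{positive state} with parameters $(B,\alpha)\in(0,\infty)^2$ is a normalized $u\in X$, $u\geq0$, such that
\begin{equation}\label{state}
(H_B-2\alpha V_{u^2})u=\lambda u
\end{equation}
for some $\lambda\in\R$. If $\ph\in H^1_A(\R^3)$ is a non-negative solution of \eqref{choquard} with $\|\ph\|^2=\alpha>0$, then $\ph/\sqrt\alpha$ is a positive state, as one sees by taking the real part. If $u$ is a positive state, then the dilation
\begin{equation}\label{dilation}
u^{(s)}(x):=s^{3/2}u(sx)\quad\text{is a positive state with parameters }(s^2B,s\alpha)
\end{equation}
and eigenvalue $s^2\lambda$.

A positive state $u$ is the ground state of the operator in \eqref{state}. Hence $\lambda<B$, and $u$ decays exponentially by Agmon's estimate. Since $u\in H^{n+1}$ implies, by Hardy's inequality, that $V_{u^2}$ has $n$ bounded derivatives, elliptic regularity shows inductively that $u$ is a Schwartz function. Thus $V_{u^2}$ is smooth and all its derivatives vanish at infinity. With
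$$
w:=\sqrt{8\pi\alpha}\,u,\qquad W:=2\alpha V_{u^2},\qquad L:=H_B-\lambda-W,
$$
equation \eqref{state} becomes
\begin{equation}\label{system}
Lw=0,\qquad -\Delta W=w^2 .
\end{equation}
By Lemma~\ref{planes}, after a translation in $z$ the functions $w$ and $W$ are symmetric, with negative derivatives in $r>0$ and in $z>0$. We then call $u$ \emph{centered}. In particular, $\sqrt\alpha\,u$ solves \eqref{choquard}. The linearization of \eqref{system} has the quadratic form
$$
\FF(p,P):=\int\Big(|\nabla p|^2+(a^2-\lambda-W)p^2+\tfrac12|\nabla P|^2-2wpP\Big)dx .
$$

\begin{lemma}\label{picone}
Let $u$ be a centered positive state, and let either
\begin{itemize}
\item[(a)] $\Omega=\{r>0\}$, $(\bar p,\bar P)=(|\partial_rw|,|\partial_rW|)$, $U=r^{-2}$, $\kappa=Ba$, or
\item[(b)] $\Omega=\{z\neq0\}$, $(\bar p,\bar P)=(|\partial_zw|,|\partial_zW|)$, $U=\kappa=0$.
\end{itemize}
Then, for real Lipschitz functions $p,P$ with compact support in $\Omega$,
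\begin{multline*}
\FF(p,P)+\int U\big(p^2+\tfrac12P^2\big)\\
=\int\Big(\bar p^2\Big|\nabla\frac p{\bar p}\Big|^2+\frac{\bar P^2}2\Big|\nabla\frac P{\bar P}\Big|^2+w\bar p\bar P\Big(\frac p{\bar p}-\frac P{\bar P}\Big)^2+\frac{\kappa w}{\bar p}\,p^2\Big)\geq0 .
\end{multline*}
\end{lemma}

\begin{proof}
Differentiating \eqref{system} gives $(L+U)\bar p=w\bar P+\kappa w$ and $(-\Delta+U)\bar P=2w\bar p$ in $\Omega$. Now apply, to both pairs $(p,\bar p)$ and $(P,\bar P)$, the ground state substitution
\begin{equation}\label{gss}
\sprod{p}{Tp}=\int\Big(\bar p^2\,|\nabla(p/\bar p)|^2+\frac{T\bar p}{\bar p}\,p^2\Big),
\end{equation}
which holds for any Schr\"odinger operator $T$ and positive $\bar p\in C^2(\Omega)$.
\end{proof}

\begin{lemma}\label{gauss}
Let $u$ be a centered positive state and $\rho=u^2$. Then there is a probability measure $\mu$ on $(0,\infty)^2$ such that
$$
\hat\rho(k)=\int e^{-t_1|k_\perp|^2-t_2k_3^2}\,d\mu(t).
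$$
In particular, $\hat\rho>0$ and $k\cdot\nabla\hat\rho\leq0$.
\end{lemma}

\begin{proof}
For a smooth symmetric function $f$ let $f_{jl}:=(-\partial_\sigma)^j(-\partial_\tau)^lf$, where $\sigma=r^2$ and $\tau=z^2$. The formula $z^{-1}\partial_zf(r,z)=\int_0^1(\partial_z^2f)(r,tz)\,dt$ and its analogue in $r$ show that $f_{jl}$ is smooth and symmetric. Using this formula for $|z|\leq1$, the product rule for $|z|\geq1$, and likewise in $r$, we see that $r^j|z|^lf_{jl}(x)$ is controlled by finitely many derivatives of $f$ in the ball of radius $2$ about $x$.

We prove $w_{jl}\geq0$ and $W_{jl}\geq0$ by induction on $j+l$. For $j+l\leq1$ this is Lemma~\ref{planes}. Let $j+l\geq2$ and put
$$
p:=r^j|z|^lw_{jl},\qquad P:=r^j|z|^lW_{jl},\qquad U_{jl}:=\frac{j^2}{r^2}+\frac{l(l-1)}{z^2}.
$$
Then $p$ and $P$ are continuous, they vanish at infinity, and $p\in L^1$. Let $\Omega_{jl}$ be $\R^3$ with the axis $\{r=0\}$ removed if $j\geq1$, and the plane $\{z=0\}$ removed if $l\geq1$. From $\Delta=4\sigma\partial_\sigma^2+4\partial_\sigma+4\tau\partial_\tau^2+2\partial_\tau$ we find that, in $\Omega_{jl}$,
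$$
r^j|z|^l(\Delta f)_{jl}=(\Delta-U_{jl})\big(r^j|z|^lf_{jl}\big).
$$
Moreover $(a^2w)_{jl}=a^2w_{jl}-\frac14jB^2w_{j-1,l}$. By the Leibniz rule and the induction hypothesis, $(Ww)_{jl}\geq Ww_{jl}+wW_{jl}$ and $(w^2)_{jl}\geq2ww_{jl}$. So \eqref{system} implies
$$
(L+U_{jl})p\geq wP,\qquad(-\Delta+U_{jl})P\geq2wp\qquad\text{in }\Omega_{jl}.
$$
The functions $p_\eps:=(-p-\eps)_+$ and $P_\eps:=(-P-\eps)_+$ have compact support in $\Omega_{jl}$. We test the two inequalities with $p_\eps$ and $P_\eps/2$, use $-p\leq p_\eps+\eps$ and $-P\leq P_\eps+\eps$, and add. The result is
$$
\FF(p_\eps,P_\eps)+\int U_{jl}\big(p_\eps^2+\tfrac12P_\eps^2\big)\leq\eps\int\big((|\lambda|+W+w)|p|+w|P|\big)=O(\eps).
$$
If $j\geq2$ we apply Lemma~\ref{picone}~(a). Otherwise $l\geq1$, and we apply Lemma~\ref{picone}~(b). In both cases $U_{jl}-U>0$ almost everywhere, and
$$
\int(U_{jl}-U)\big(p_\eps^2+\tfrac12P_\eps^2\big)\leq O(\eps).
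$$
Letting $\eps\to0$ we obtain $p,P\geq0$, which completes the induction.

It follows that $\rho_{jl}\geq0$ for all $j,l$. By Bernstein's theorem in two variables \cite[Section~4.2]{Bochner}, a continuous function of $(\sigma,\tau)\in[0,\infty)^2$ with this property is the Laplace transform of a finite positive measure on $[0,\infty)^2$. Since $\rho$ vanishes at infinity, this measure does not charge the axes. Hence $\rho$ is a positive superposition of centered Gaussians, and so is $\hat\rho$, with $\hat\rho(0)=1$.
\end{proof}

The next lemma is the correlation inequality mentioned in the introduction.

\begin{lemma}\label{ginibre}
Let $0<B_1\leq B_2$, and let $W_1,W_2$ be real and even with $|\hat W_1|\leq\hat W_2\in L^1$. Suppose that $\inf\sigma(H_{B_i}-W_i)<B_i$, and let $\rho_i=u_i^2$ be the ground state densities. Then $|\hat\rho_1|\leq\hat\rho_2$.
\end{lemma}

\begin{proof}
Put $x=(y+y')/\sqrt2$, $x'=(y-y')/\sqrt2$ and $\Psi(y,y'):=u_1(x)u_2(x')$. The $u_i$ are even, so $\Psi(y,y')=\Psi(y',y)$. Let $c_k(y)=\cos(k\cdot y/\sqrt2)$ and $s_k(y)=\sin(k\cdot y/\sqrt2)$. Then
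\begin{equation}\label{trig}
\cos k\cdot x'+\cos k\cdot x=2c_k(y)c_k(y'),\qquad\cos k\cdot x'-\cos k\cdot x=2s_k(y)s_k(y').
\end{equation}
Therefore $\Psi$ is the non-degenerate ground state of $h\otimes1+1\otimes h-K$, where $h=H_{\bar B}$ with $\bar B^2=(B_1^2+B_2^2)/2$, and $K$ is multiplication by
\begin{multline*}
K(y,y')=\frac{B_2^2-B_1^2}4\,y_\perp\cdot y'_\perp\\
+\int\Big((\hat W_2+\hat W_1)c_k(y)c_k(y')+(\hat W_2-\hat W_1)s_k(y)s_k(y')\Big)\frac{dk}{(2\pi)^3}.
\end{multline*}
The form domain of this operator is that of $h\otimes1+1\otimes h$.

We regard $\Psi$ as the kernel of a self-adjoint Hilbert--Schmidt operator, $\Psi=\sum_n\mu_n\,e_n\otimes e_n$ with real orthonormal $e_n$. Let $\Psi_\pm=\sum_n(\mu_n)_\pm\,e_n\otimes e_n$ and $\tilde\Psi=\Psi_++\Psi_-$. The norm of $\Psi$ and the expectation $2\sum_n\mu_n^2\|h^{1/2}e_n\|^2$ of $h\otimes1+1\otimes h$ do not depend on the signs of the $\mu_n$. So $\Psi_\pm$ belong to the form domain, and the energy of $\Psi$ minus that of $\tilde\Psi$ equals $4\int K\Psi_+\Psi_-$. For bounded real $g$,
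\begin{equation}\label{schur}
\int g(y)g(y')\Psi_+\Psi_-\,dydy'=\sum_{n,m}(\mu_n)_+(\mu_m)_-\sprod{e_n}{ge_m}^2\geq0 .
\end{equation}
By truncation, the left side is also non-negative if $g$ is a component of $y_\perp$. Hence $\int K\Psi_+\Psi_-\geq0$. Thus $\tilde\Psi$ is a ground state as well, and $\tilde\Psi=\pm\Psi$. This means that the $\mu_n$ all have the same sign, so $\int g(y)g(y')\Psi^2\geq0$ by the computation in \eqref{schur}. In view of \eqref{trig}, the choices $g=c_k$ and $g=s_k$ give $\hat\rho_2(k)\pm\hat\rho_1(k)\geq0$.
\end{proof}

\begin{theorem}\label{compare}
Let $u_1,u_2$ be centered positive states with parameters $B_1\leq B_2$ and $\alpha_1\leq\alpha_2$. Then their densities satisfy $\hat\rho_1\leq\hat\rho_2$.
\end{theorem}

\begin{proof}
Let $W_1$, $\lambda_1$ and $L_1$ belong to $u_1$, so that $\hat W_1=8\pi\alpha_1|k|^{-2}\hat\rho_1>0$. We claim that there is an $R>0$ such that, for all $s\geq1$, the inequality
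\begin{equation}\label{low}
\alpha_1\hat\rho_1(k)\leq s\alpha_2\hat\rho_2(k/s)\qquad\text{for }|k|\leq R
\end{equation}
implies
\begin{equation}\label{all}
\hat\rho_1(k)\leq\hat\rho_2(k/s)\qquad\text{for all }k\in\R^3 .
\end{equation}

\emph{The claim implies the theorem.} The set of $s\geq1$ satisfying \eqref{low} is closed, and it contains all large $s$ because $\hat\rho_2(0)=1$. Let $s_0$ be its minimum. If $s_0>1$, then \eqref{all} and $\hat\rho_2>0$ show that \eqref{low} is strict for $s=s_0$. By compactness of the ball, \eqref{low} persists for some $s<s_0$, a contradiction. So $s_0=1$, and \eqref{all} is the assertion.

\emph{Proof of the claim.} Assume \eqref{low}. By \eqref{dilation}, $u_2^{(s)}$ is the ground state of $H_{s^2B_2}-W^{(s)}$, where $\hat W^{(s)}(k)=8\pi s\alpha_2|k|^{-2}\hat\rho_2(k/s)$. Define real even functions $f$ and $\tilde W$ by
$$
\hat f:=(\hat W_1-\hat W^{(s)})_+,\qquad\tilde W:=W_1-f .
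$$
Then $0\leq\hat f\leq\hat W_1$ and, by \eqref{low}, $\hat f=0$ for $|k|\leq R$. Since $\hat W_1\in L^1$, we have $\|f\|_\infty<B_1-\lambda_1$ if $R$ is large, and then $H_{B_1}-\tilde W$ has a ground state $\tilde u$. Let $\tilde\rho=\tilde u^2$. The Fourier transform of $\tilde W$ is $\min(\hat W_1,\hat W^{(s)})$, so Lemma~\ref{ginibre} gives
\begin{equation}\label{tilde}
\hat{\tilde\rho}(k)\leq\hat\rho_2(k/s)\qquad\text{for all }k.
\end{equation}
It remains to show that $\tilde u=u_1$.

From \eqref{tilde} and $s\alpha_2\geq\alpha_1$ we get $\hat f\leq8\pi\alpha_1|k|^{-2}(\hat\rho_1-\hat{\tilde\rho})_+$. Let $y=\tilde u-u_1$. Since $L_1u_1=0$ and $\tilde u$ is the ground state of $L_1+f$,
\begin{equation}\label{upper}
\sprod{y}{L_1y}=\sprod{\tilde u}{L_1\tilde u}\leq\int f(\rho_1-\tilde\rho)\leq\frac{8\pi\alpha_1}{R^2}\|\rho_1-\tilde\rho\|^2\leq\frac{C}{R^2}\|y\|_{H^1}^2 .
\end{equation}
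In the last step we used $\|\rho_1-\tilde\rho\|\leq\|y\|_4\|u_1+\tilde u\|_4$, the Sobolev inequality, and $\|\nabla\tilde u\|^2\leq B_1+\|\tilde W\|_\infty\leq B_1+W_1(0)$. On the other hand, if $\delta>0$ is the spectral gap of $L_1$, then
$$
\sprod{y}{L_1y}\geq\delta\big(1-\sprod{u_1}{\tilde u}^2\big)\geq\frac\delta2\|y\|^2 ,
$$
because $0\leq\sprod{u_1}{\tilde u}\leq1$. Together with $L_1\geq-\Delta-B_1-W_1(0)$ this gives $\sprod{y}{L_1y}\geq c\|y\|_{H^1}^2$. The constants $c$ and $C$ depend only on $u_1$ and its parameters. For $R^2>C/c$, \eqref{upper} forces $y=0$.
\end{proof}

\begin{theorem}\label{unique}
Let $B>0$.
\begin{itemize}
\item[(i)] For every $\alpha>0$ there is exactly one centered positive state $u_{B,\alpha}$. Its eigenvalue $\lambda(B,\alpha)$ is strictly decreasing in $\alpha$.
\item[(ii)] The minimizers of $\EE^B$ are exactly the images of $Q_B:=u_{B,1}$ under the transformations \eqref{group}.
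\end{itemize}
\end{theorem}

\noindent\emph{Remark.} By (i), a positive solution of \eqref{choquard} is determined, up to a translation in $z$, by its norm and also by $\lambda$. Since $\EE^B(\sqrt\alpha\,\ph^{(\alpha)})=\alpha^3\EE^{B/\alpha^2}(\ph)$, part (ii) shows that $\sqrt\alpha\,u_{B,\alpha}$ is, up to \eqref{group}, the only minimizer of $\EE^B$ subject to $\|\ph\|^2=\alpha$.

\begin{proof}
A minimizer exists by \cite{GHW}. By Lemma~\ref{positive}, every minimizer is the image under \eqref{group} of a positive state with parameters $(B,1)$, which we may take to be centered. With \eqref{dilation} we obtain positive states for all parameters. Two centered positive states with the same parameters have the same density, by Theorem~\ref{compare}, and so they coincide. This proves (ii) and the first part of (i). If $\alpha_1<\alpha_2$, then the variational principle with trial function $u_{B,\alpha_1}$, together with $0<\hat\rho_1\leq\hat\rho_2$, gives
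\begin{equation}\label{lambda}
\lambda(B,\alpha_2)-\lambda(B,\alpha_1)\leq2\alpha_1D(\rho_1)-2\alpha_2D(\rho_1,\rho_2)\leq-2(\alpha_2-\alpha_1)D(\rho_1)<0 .
\end{equation}
\end{proof}

\section{Non-Degeneracy}
In this section $Q=Q_B$ and $\rho=Q^2$, and $w,W,L,\lambda$ refer to this positive state. The second order term in the expansion of $\EE^B(\ph)-\lambda\|\ph\|^2$ at $\ph=Q$ is the real quadratic form
$$
\HH(\xi):=\|D_A\xi\|^2-\int(\lambda+W)|\xi|^2-4D(Q\Rea\xi),\qquad\xi\in H^1_A(\R^3).
$$
Since $Q$ is a minimizer, $\HH\geq0$ on $\mathcal T:=\{\xi\in H^1_A(\R^3)\mid\Rea\sprod Q\xi=0\}$. By the invariance \eqref{group}, $\HH$ vanishes on the subspace
$$
\mathcal N:=\operatorname{span}_\R\big\{iQ,\ (\partial_1-iA_1)Q,\ (\partial_2-iA_2)Q,\ \partial_3Q\big\}\subset\mathcal T .
$$

\begin{theorem}\label{nondeg}
Let $B>0$. If $\xi\in\mathcal T$ and $\HH(\xi)=0$, then $\xi\in\mathcal N$.
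\end{theorem}

\begin{proof}
Let $\Phi:=\frac1{2\pi}V_{w\Rea\xi}$. Then $-\Delta\Phi=2w\Rea\xi$, and
\begin{equation}\label{field}
-4D(Q\Rea\xi)=\int\big(\tfrac12|\nabla\Phi|^2-2w\Phi\Rea\xi\big).
\end{equation}
The form $\HH$ is invariant under rotations about the $z$-axis, under $z\mapsto-z$, and under $\xi(r,\theta,z)\mapsto\overline{\xi(r,-\theta,z)}$. Expanding in a Fourier series in $\theta$, we can therefore write $\xi$ as an $\HH$-orthogonal sum of elements of $\mathcal T$, on each of which $\HH$ must vanish. With real functions $p,n$ of $(r,z)$, each summand has one of the following forms: $in$; $p$, odd in $z$; $p$, symmetric; or a rotation of $p\cos m\theta-in\sin m\theta$ with $m\geq1$. In the first case $\HH(in)=\sprod n{Ln}$, so $n\in\R Q$. We treat the other three cases in turn.

\emph{Symmetric modes.} Let $G$ be the inverse of $L$ on $Q^\perp$, extended by $GQ=0$, and let $Sf:=2Q\,G(fQ)$. For bounded real $f$, first order perturbation theory shows that $Sf$ is the derivative in $L^1$, at $\eps=0$, of the ground state density of $L-\eps f$. So Lemma~\ref{ginibre}, applied to $W$ and $W+\eps f$, yields
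\begin{equation}\label{response}
\widehat{Sf}\geq0\qquad\text{if $f$ is real and even with }0\leq\hat f\in L^1 .
\end{equation}
Let $p\perp Q$ be symmetric with $\HH(p)=0$. Put $\nu:=2Qp$ and $f:=2V_\nu$. As $p$ minimizes $\HH$ on $\mathcal T$, we have $Lp-fQ\in\R Q$. Hence $p=G(fQ)$ and $\nu=Sf$. The function $\hat f=8\pi|k|^{-2}\hat\nu$ is real, even and integrable. Define $f^\sharp$ by $\widehat{f^\sharp}=|\hat f|$, and let $\eta:=Sf^\sharp$. Applying \eqref{response} to $f^\sharp\pm f$ we obtain
$$
\hat\eta\geq|\hat\nu| .
$$
Moreover $\hat\eta$ is smooth and $\hat\eta(0)=\int\eta=0$. Thus $\hat\eta$ has a minimum at $k=0$, and therefore $\int a^2\eta\leq0$.

We compare with the dilation mode $\dot Q:=\partial_sQ^{(s)}|_{s=1}$, which is orthogonal to $Q$. Let $\dot\rho:=2Q\dot Q$. By Lemma~\ref{gauss}, $\hat{\dot\rho}=-k\cdot\nabla\hat\rho\geq0$. Differentiating the equation for $Q^{(s)}$, see \eqref{dilation}, gives
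$$
L\dot Q=(g+2\lambda)Q,\qquad g:=2V_{\dot\rho}+2V_\rho-4a^2 .
$$
So $\dot\rho=Sg$, and by the symmetry of $G$,
$$
\int f^\sharp\dot\rho=\int g\eta\geq2D(\dot\rho,\eta)+2D(\rho,\eta).
$$
On the other hand, $\hat{\dot\rho}\geq0$ and $|\hat\nu|\leq\hat\eta$ imply $\int f^\sharp\dot\rho\leq2D(\dot\rho,\eta)$. Hence $D(\rho,\eta)\leq0$. Since $\hat\rho>0$ and $\hat\eta\geq0$, we conclude that $\eta=0$. It follows that $\nu=0$ and $p=0$.

\emph{Modes that are odd in $z$.} Here $\Phi$ is odd too, and $\HH(p)=\FF(p,\Phi)$ by \eqref{field}. We approximate $(p,\Phi)$ in $X\times\dot H^1$ by smooth functions with compact support in $\{z\neq0\}$. By Lemma~\ref{picone}~(b) and Fatou's lemma, $\FF(p,\Phi)$ is at least the right side of the identity in that lemma, which must then vanish. So $p/\partial_zw$ is constant, that is, $p\in\R\,\partial_3Q$.

\emph{Modes with $m\geq1$.} For $\xi=p\cos m\theta-in\sin m\theta$ we have $\Phi=P(r,z)\cos m\theta$, and \eqref{field} gives
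\begin{equation}\label{sector}
2\HH(\xi)=\FF(p,P)+\sprod n{Ln}+\int\frac{m^2}{r^2}\big(p^2+n^2+\tfrac12P^2\big)-2mB\int pn .
\end{equation}
Let $\bar p,\bar P$ be as in Lemma~\ref{picone}~(a), and let $\beta:=\bar p/w$. By Lemma~\ref{beta}, $\beta\geq a$. We write $p=\beta wh_1$ and $n=awh_2$.

First let $p,n,P$ be arbitrary smooth functions of $(r,z)$ with compact support in $\{r>0\}$. We use Lemma~\ref{picone}~(a), and \eqref{gss} with $(L+r^{-2})(aw)=B\beta w$. Then the right side of \eqref{sector} becomes
\begin{multline*}
\int w^2\Big(\beta^2|\nabla h_1|^2+a^2|\nabla h_2|^2+\frac{m^2-1}{r^2}(\beta^2h_1^2+a^2h_2^2)\\
-(m-1)Ba\beta(h_1^2+h_2^2)\Big)+J,
\end{multline*}
where
$$
J:=\int\Big(mBa\beta w^2(h_1-h_2)^2+w\bar p\bar P\Big(h_1-\frac P{\bar P}\Big)^2+\frac{\bar P^2}2\Big|\nabla\frac P{\bar P}\Big|^2+\frac{m^2-1}{2r^2}P^2\Big).
$$
Since $\partial_r(a^2w^2)=2(r^{-1}-\beta)a^2w^2$, an integration by parts shows that, for $h=h_1$ and $h=h_2$,
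$$
\int w^2\Big(a^2(\partial_rh)^2+\frac{m^2-1}{r^2}a^2h^2-(m-1)Ba\beta h^2\Big)=\int a^2w^2\Big(\partial_rh-\frac{m-1}rh\Big)^2 .
$$
In view of $\beta\geq a$, the right side of \eqref{sector} is therefore at least $J$.

For the triple $(p,n,P)$ that comes from $\xi$, the functions $p/r$, $n/r$ and $P/r$ are square integrable. So this triple can be approximated by triples of the above kind, and Fatou's lemma gives $0=2\HH(\xi)\geq J$. Hence $h_1=h_2=P/\bar P$ is a constant, and this constant is zero if $m\geq2$. For $m=1$ we find that $\xi$ is a real multiple of $(\beta\cos\theta-ia\sin\theta)Q=-(\partial_1-iA_1)Q$. Its rotations belong to $\mathcal N$ as well.
\end{proof}

\begin{corollary}\label{coercive}
Let $\mathcal M_B$ be the set of minimizers of $\EE^B$. For every $B>0$ there is a constant $c_B>0$ such that, for all normalized $\ph\in H^1_A(\R^3)$,
$$
\EE^B(\ph)\geq C(B)+c_B\dist_{H^1_A}(\ph,\mathcal M_B)^2 .
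$$
\end{corollary}

\begin{proof}
Otherwise there are normalized $\ph_n$ at distances $d_n>0$ from $\mathcal M_B$ with $\EE^B(\ph_n)-C(B)\leq d_n^2/n$. By the Hardy and diamagnetic inequalities, $\EE^B(\ph_n)\geq\frac12\|D_A\ph_n\|^2-2$. So $(\ph_n)$ is bounded in $H^1_A$, hence minimizing, and $d_n\to0$ by \cite{GHW}. The maps \eqref{group} are isometries of $H^1_A$, and the images of $Q$ tend weakly to zero as $|v|\to\infty$. Thus for large $n$ the distance is attained, and by Theorem~\ref{unique} we may assume that it is attained at $Q$.

The unit vectors $\xi_n:=(\ph_n-Q)/d_n$ are orthogonal to $\mathcal N$ in the real inner product of $H^1_A$. They satisfy $\Rea\sprod Q{\xi_n}=O(d_n)$ and $\HH(\xi_n)\leq1/n+O(d_n)$. Since $\lambda<B$, the form $\|D_A\xi\|^2-\lambda\|\xi\|^2$ is equivalent to the squared $H^1_A$-norm, while the other terms of $\HH$ are weakly continuous. So a weak limit point $\xi$ of $(\xi_n)$ is non-zero, belongs to $\mathcal T$, is orthogonal to $\mathcal N$, and satisfies $\HH(\xi)\leq0$. This contradicts Theorem~\ref{nondeg}.
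\end{proof}

\section{Dependence on the Parameters}
A \emph{least action solution} of \eqref{choquard} is one that minimizes $I(\ph):=\EE^B(\ph)-\lambda\|\ph\|^2$ among all non-zero solutions in $H^1_A(\R^3)$ with the given $\lambda$.

\begin{theorem}\label{param}
\begin{itemize}
\item[(i)] The map $B\mapsto Q_B\in X$ is real analytic on $(0,\infty)$.
\item[(ii)] The energy $C(B)$ is real analytic, strictly increasing and strictly convex on $(0,\infty)$.
\item[(iii)] For $\lambda\geq B$, equation \eqref{choquard} has no positive solution in $H^1_A(\R^3)$. For each $\lambda<B$ it has exactly one, up to translations in $z$. Up to \eqref{group}, this is also the only least action solution.
\end{itemize}
\end{theorem}

\begin{proof}
(i) Let $X_s$ be the space of real symmetric functions in $X$. The map
$$
(u,\lambda,B)\mapsto\big(H_Bu-2V_{u^2}u-\lambda u,\ \|u\|^2-1\big)
$$
from $X_s\times\R^2$ to $X_s^*\times\R$ is a continuous polynomial. At $Q_B$ its derivative in $(u,\lambda)$ is a compact perturbation of an isomorphism, because $\lambda<B$. If $(p,\mu)$ lies in the kernel, then $p\perp Q_B$ and $\HH(p)=0$. So $p=0$ by Theorem~\ref{nondeg}, and then $\mu=0$. The implicit function theorem provides an analytic branch of solutions. Along it the operator $H_B-2V_{u^2}$ is continuous in the norm resolvent sense, so $\lambda$ remains its lowest eigenvalue and $u$ remains positive. By Theorem~\ref{unique} the branch consists of the functions $Q_B$.

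(ii) By (i), $C$ is analytic. Since $Q_B$ is a constrained critical point, $BC'(B)=2\|aQ_B\|^2>0$. The function $s\mapsto\EE^B(Q_B^{(s)})$ has a minimum at $s=1$, so that $2\|\nabla Q_B\|^2-2\|aQ_B\|^2=D(Q_B^2)$. Combining these identities we obtain
$$
BC'(B)-C(B)=\tfrac12D(Q_B^2),\qquad\text{and hence}\qquad BC''(B)=\frac12\frac d{dB}D(Q_B^2).
$$
By Theorem~\ref{compare}, $D(Q_B^2)$ is non-decreasing in $B$, and it can take the same value twice only if $Q_{B_1}=Q_{B_2}$ for some $B_1<B_2$. Subtracting the two equations \eqref{state} shows that this is impossible. So $C''$ is non-negative and vanishes on no interval.

(iii) We know that $\lambda(B,\alpha)<B$ is strictly decreasing in $\alpha$. It is continuous by (i), since $\lambda(B,\alpha)=\alpha^2\lambda(B/\alpha^2,1)$, and it tends to $-\infty$ as $\alpha\to\infty$ by \eqref{lambda}. For $\alpha\leq1$, Theorem~\ref{compare} gives $\|V_{u_{B,\alpha}^2}\|_\infty\leq V_{Q_B^2}(0)$, so $\lambda(B,\alpha)\to B$ as $\alpha\to0$. Thus each $\lambda<B$ equals $\lambda(B,\alpha)$ for exactly one $\alpha$. This proves the first two statements.

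If $\ph\neq0$ solves \eqref{choquard} with this $\lambda$, then $I(t\ph)=(2t^2-t^4)D(|\ph|^2)$. With the remark after Theorem~\ref{unique} it follows that
$$
I(\ph)\geq I\big(\sqrt\alpha\,\ph/\|\ph\|\big)\geq I(\sqrt\alpha\,u_{B,\alpha}),
$$
and that equality holds throughout only if $\ph$ is an image of $\sqrt\alpha\,u_{B,\alpha}$ under \eqref{group}.
\end{proof}

\appendix
\section{Appendix}
The first lemma is an application of the method of moving planes. See \cite{MZ} for the case $B=0$, and \cite{CWZZ} for local nonlinearities with partial confinement.

\begin{lemma}\label{planes}
Let $u$ be a positive state. After a translation in $z$, the functions $w$ and $W$ in \eqref{system} are symmetric. Moreover, $\partial_rw,\partial_rW<0$ for $r>0$, and $\partial_zw,\partial_zW<0$ for $z>0$.
\end{lemma}

\begin{proof}
Let $e$ be a unit vector. We consider $e\perp e_3$ with $t>0$, and $e=e_3$ with $t\in\R$. Let $\Sigma_t=\{x\cdot e>t\}$, and let a superscript $t$ denote reflection at $\partial\Sigma_t$. In $\Sigma_t$ we have $a\geq a^t$, strictly if $e\perp e_3$, and $y:=w-w^t$ satisfies
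\begin{align}
(H_B-\lambda)y&=-\big(a^2-(a^t)^2\big)w^t+Wy+(W-W^t)w^t,\label{mp1}\\
(W-W^t)(x)&=\frac1{4\pi}\int_{\Sigma_t}\Big(\frac1{|x-x'|}-\frac1{|x^t-x'|}\Big)\big((w+w^t)y\big)(x')\,dx'.\label{mp2}
\end{align}
The kernel in \eqref{mp2} is positive and less than $|x-x'|^{-1}$. Let $\Omega_t=\{x\in\Sigma_t\mid y>0\}$, and let $y_+$ be $y$ on $\Omega_t$ and zero elsewhere. We test \eqref{mp1} with $y_+$ and use that $w^t\leq w$ on $\Omega_t$. Since $\lambda<B$, the H\"older, Sobolev and Hardy--Littlewood--Sobolev inequalities give
$$
c\|y_+\|_{H^1}^2\leq\int Wy_+^2+\frac{D(wy_+)}{2\pi}\leq C\big(\|W\|_{L^4(\Omega_t)}+\|w\|_{L^3(\Omega_t)}^2\big)\|y_+\|_{H^1}^2 .
$$
So $\Omega_t$ is empty whenever the last bracket is small, and in particular for large $t$.

Let $t_0$ be the infimum of the admissible $t$ such that $\Omega_{t'}$ is empty for all $t'\geq t$. It is finite because $w$ is positive and decays. Suppose that $t_0$ is admissible. At $t=t_0$ we have $y\leq0$ and, by \eqref{mp1} and \eqref{mp2}, $Ly\leq0$ in $\Sigma_{t_0}$. By the strong maximum principle, either $y<0$ or $y\equiv0$. If $y<0$, the indicator function of $\Omega_t$ tends to zero almost everywhere as $t\to t_0$. Then $\Omega_t$ is empty for $t$ near $t_0$, which is a contradiction. So $y\equiv0$.

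For $e=e_3$ this is the symmetry in $z$, and we translate so that $t_0=0$. For $e\perp e_3$, $y\equiv0$ is incompatible with \eqref{mp1}. Hence $t_0=0$ for all these $e$, which gives axial symmetry. In both cases $\partial_ew\leq0$ in $\Sigma_0$. Writing $\partial_eW$ in terms of $\partial_e(w^2)$ with the kernel of \eqref{mp2}, we see that $\partial_eW<0$ in $\Sigma_0$. Finally, $L(-\partial_ew)=(\partial_ea^2-\partial_eW)w>0$ in $\Sigma_0$, so the non-negative function $-\partial_ew$ has no zero there.
\end{proof}

In the following $\psi^*$ denotes the function obtained by symmetric decreasing rearrangement of $|\psi(\cdot,z)|$ in each plane $z=\mathrm{const}$. Recall that rearrangement does not increase $L^2$-distances \cite[Theorem~3.5]{LL}.

\begin{lemma}\label{beta}
Let $W>0$ be locally H\"older continuous, vanishing at infinity, independent of $\theta$, and non-increasing in $r$. Let $u$ be the ground state of $H_B-W$, with eigenvalue $\lambda$. Then
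\begin{itemize}
\item[(i)] $u$ is independent of $\theta$, and $\beta:=-\partial_ru/u\geq a$,
\item[(ii)] $\|D_A\psi\|^2\geq\int(\lambda+W)(\psi^*)^2$ for all $\psi\in H^1_A(\R^3)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Consider the closed convex cone of $L^2$-functions $e^{-Br^2/4}g(r,z)$ with $g\geq0$ non-increasing in $r$. By Mehler's formula, $e^{-t(-\Delta_\perp+a^2)}$ acts on $g$ as a Gaussian convolution in $x_\perp$, followed by a dilation and multiplication by $e^{-Bt}$. So it preserves the cone, as do $e^{t\partial_z^2}$ and $e^{tW}$. By the Trotter formula, $e^{-t(H_B-W-\lambda)}$ preserves the cone too. Letting $t\to\infty$ we see that the cone contains $u$.

(ii) By density we may assume that $\psi\in C_0^\infty(\R^3)$. Put $q=\psi^*$. We fix $z$ and work in the plane. Where $f:=|\psi|$ is positive, $|D_A^\perp\psi|^2=|\nabla f|^2+f^2|b|^2$, with $b=A+\operatorname{Im}(\nabla\psi/\psi)$ and $\curl b=B$. For a regular value $t\in(0,\max f)$ define $r(t)$ by $|\{f>t\}|=\pi r(t)^2$, and put
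$$
\ell=2\pi r(t),\qquad I_\pm=\int_{\{f=t\}}|\nabla f|^{\pm1} .
$$
We evaluate $a$ and $\beta$ at $r(t)$. By Stokes' theorem, $\int_{\{f=t\}}|b|\geq B\pi r(t)^2=a\ell$. By the isoperimetric and Schwarz inequalities, $\ell^2\leq I_+I_-$. Using the Schwarz inequality again, then $(I_+-t\beta\ell)^2\geq0$, and then (i), we get
\begin{align*}
\int_{\{f=t\}}\frac{|D_A^\perp\psi|^2}{|\nabla f|}\geq I_++\frac{t^2a^2\ell^2}{I_+}&\geq2t\beta\ell-t^2(\beta^2-a^2)\frac{\ell^2}{I_+}\\
&\geq2t\beta\ell-t^2(\beta^2-a^2)I_- .
\end{align*}
We integrate over $t$, using Sard's theorem and the coarea formula. By the divergence theorem on discs, $\int2t\beta\ell\,dt=-\int q^2\Delta_\perp\log u\,dx_\perp$. Moreover,
$$
\int t^2(\beta^2-a^2)I_-\,dt\leq\int(\beta^2-a^2)q^2\,dx_\perp .
$$
Indeed, $f$ and $q$ are equimeasurable, and $r(q(x_\perp))=|x_\perp|$ unless $q(x_\perp)$ is zero or one of the countably many levels of positive measure. Since $\Delta_\perp\log u+\beta^2=\Delta_\perp u/u$, we arrive at
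$$
\int|D_A^\perp\psi|^2\,dx_\perp\geq\int\frac{(-\Delta_\perp+a^2)u}u\,q^2\,dx_\perp .
$$
Finally, taking difference quotients in $z$ shows that $\|\partial_z\psi\|\geq\|\partial_zq\|$, and $\|\partial_zq\|^2\geq-\int q^2\,\partial_z^2u/u$ by \eqref{gss} in the variable $z$. Adding the transverse and longitudinal bounds proves (ii).
\end{proof}

\begin{lemma}[Wu and Zhang \cite{WZ}]\label{positive}
Every minimizer $\ph$ of $\EE^B$ is the image under \eqref{group} of a positive state with parameters $(B,1)$.
\end{lemma}

\begin{proof}
Let $\rho=|\ph|^2$, so that $\rho^*=(\ph^*)^2\in L^1\cap L^3$. The potential $W=2V_{\rho^*}$ satisfies the hypotheses of Lemma~\ref{beta}, because convolutions of symmetric decreasing functions in the plane are symmetric decreasing. With $u$ and $\lambda$ as in that lemma,
$$
C(B)=\EE^B(\ph)\geq\lambda+2D(\rho^*)-D(\rho)=\EE^B(u)+D(\rho^*-u^2)+\big(D(\rho^*)-D(\rho)\big).
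$$
The last term is non-negative by Riesz' rearrangement inequality, applied to each pair of planes. Hence $\EE^B(u)=C(B)$, $\rho^*=u^2$ and $D(\rho)=D(\rho^*)$. In particular $u$ is a positive state.

The kernel $(|x_\perp|^2+(z-z')^2)^{-1/2}$ is strictly decreasing in $|x_\perp|$. By the equality case of Riesz' inequality \cite[Theorem~3.9]{LL}, for almost every $(z,z')$ the functions $\rho(\cdot,z)$ and $\rho(\cdot,z')$ are translates of their rearrangements by one and the same vector. This vector is thus independent of $z$, and after a magnetic translation $|\ph|=u>0$. As a solution of \eqref{choquard}, $\ph$ is of class $C^1$, so $\ph=e^{i\vartheta}u$ with $\vartheta\in C^1(\R^3)$. The term $2u^2A\cdot\nabla\vartheta=Bu^2\partial_\theta\vartheta$ integrates to zero over circles about the axis. Therefore $\EE^B(\ph)=\EE^B(u)+\int u^2|\nabla\vartheta|^2$, and $\vartheta$ is constant.
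\end{proof}

\end{document}
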